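# Large Deviations for Random Surfaces with Regularly Varying Increments: Minimal Cracks and the Mumford–Shah Functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\phi$ be the gradient field on a cube of side $n$ in $\mathbb Z^d$, $d\ge2$, whose edge weight is a symmetric density with tail index $\alpha>0$ satisfying a mild unimodality condition. We prove that $\phi/a_n$ satisfies a full large deviation principle, with speed $n^{d-1}\log a_n$ and a good rate function, whenever $a_n\gg\sqrt{n\log n}$. The rate is $1+\alpha$ times the area of the discontinuity set of a piecewise constant limit. Thus the principle of fewest big jumps for random walks becomes a principle of minimal cracks. For normal mixtures, including the Student and stable densities, we also treat the threshold $a_n\asymp\sqrt{n\log n}$. There the rate function is the Mumford–Shah functional, which is Griffith's energy for brittle fracture. The results need neither a finite mean, nor low temperature, nor uniqueness of Gibbs states.

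## 1 Introduction

This paper establishes large deviation principles for random surfaces whose increments have heavy tails. Fix $d\ge2$ and let $\Lambda_n=\{0,\dots,n-1\}^d$. Let $E_n$ be the set of its edges $e=(x,x+\mathbf e_i)$, and write $\nabla_e\phi=\phi(x+\mathbf e_i)-\phi(x)$. Given an even, positive probability density $p$, consider the field with $\phi(0)=0$ and law
$$
\mathbf P(d\phi)=\frac1{Z_n}\prod_{e\in E_n}p(\nabla_e\phi)\prod_{x\ne0}d\phi(x). \tag{1.1}
$$
This is the gradient Gibbs measure with potential $V=-\log p$ and free boundary. We assume that, for some $\alpha>0$,
$$
\lim_{x\to\infty}\frac{\log p(x)}{\log x}=-(1+\alpha), \tag{1.2}
$$
as is the case when $p$ is regularly varying with index $-(1+\alpha)$. Our object is the rescaled surface $u_n(y)=\phi(\lfloor ny\rfloor)/a_n$ on the unit cube $Q=(0,1)^d$, where $a_n\to\infty$.

For $d=1$, (1.1) is the law of a random walk, and the subject is well developed. One-big-jump estimates go back to Nagaev (1969), their range is described in Denisov et al. (2008), and Hult et al. (2005) gave a functional version. Rhee, Blanchet and Zwart (2019) reached events that need several jumps. For regularly varying steps with $\alpha>1$ and $a_n=n$, they proved that $\mathbf P(u_n\in A)$ decays like $n^{-(\alpha-1)J}$, up to a slowly varying factor. Here $J$ is the least number of jumps of a step function in $A$, and $A$ must satisfy a separation condition. They also showed that a full large deviation principle (LDP) fails in the $J_1$ topology, and they linked the exponent to impulse control. Weibull and lognormal steps are treated in Bazhba et al. (2020) and Su and Rhee (2024). All of this work relies on independent increments, from which the largest few can be removed.

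For $d\ge2$ that method is unavailable. The increments sum to zero around every plaquette, so they are strongly dependent. Moreover, detaching a positive fraction of the surface takes of order $n^{d-1}$ big increments.

The known LDPs for random surfaces have speed $n^d$ and need a potential that grows at least linearly; see Deuschel et al. (2000), Sheffield (2005), Kotecký and Luckhaus (2014) and Cicalese et al. (2020). Under (1.2) the potential is logarithmic and non-convex, and the relevant costs are of smaller order than $n^d$. For such potentials Sellke (2024) proved localization, but we know of no LDP. At zero temperature, discrete energies of this kind are known to $\Gamma$-converge to free-discontinuity functionals (Chambolle, 1995; Morini and Negri, 2003; Ruf, 2019). At positive temperature, cracks in one-dimensional chains were analysed by Jansen et al. (2021).

Our first main result, Theorem 3.1, covers every scale $a_n\gg\sqrt{n\log n}$, and in particular $a_n=n$. It states that $u_n$ satisfies a full LDP with speed $n^{d-1}\log a_n$ and a good rate function. The rate is finite only for piecewise constant $u$, and for these it equals
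$$
(1+\alpha)\int_{J_u}|\nu_u|_1\,d\mathcal H^{d-1}. \tag{1.3}
$$
Here $J_u$ is the jump set of $u$ and $\nu_u$ is its unit normal. So the area of a crack replaces the number of jumps, and a minimal partition problem replaces impulse control. Each broken edge costs the full exponent $1+\alpha$ of the density. A jump of a walk costs only $\alpha-1$, because it gains a factor $n$ from its size and another from its location.

Our second main result, Theorem 3.3, identifies what happens at the threshold when $p$ is a normal mixture. For $a_n=c\sqrt{n\log n}$, the LDP holds with speed $n^{d-1}\log n$ and rate function
$$
\frac{c^2}{2\sigma^2}\int_Q|\nabla u|^2\,dy+\frac{1+\alpha}2\int_{J_u}|\nu_u|_1\,d\mathcal H^{d-1}, \tag{1.4}
$$
where $\sigma^2\in(0,\infty)$ is an effective variance. This is the functional of Mumford and Shah (1989), with the anisotropy of the lattice. It is also the scalar Griffith energy on which the variational theory of fracture is built (Francfort and Marigo, 1998). In contrast with random walks, the threshold is of order $\sqrt{n\log n}$ for every $\alpha>0$, even when $p$ has no mean.

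The proofs attach a latent scale to each edge, given which the field is log-concave. For normal mixtures this device is due to Biskup and Kotecký (2007) and Biskup and Spohn (2011). Buchholz et al. (2026) recently used mixtures of uniformly convex potentials, including truncated Gaussians. Buchholz (2021) observed that the latent variables of a normal mixture satisfy the FKG inequality, and Sellke (2024) used this to dominate them by independent ones.

Domination by independent variables would charge a broken edge the exponent $\alpha$, which is not sharp. We instead prove a local bound in terms of spanning trees (Lemma 2.3) and combine it with a coarse-graining of cracks. For the elastic term we adapt the subadditive approach to homogenization (see Armstrong et al., 2019) to the finite-volume law of the scales. This avoids any question of uniqueness of Gibbs states, which can fail for normal mixtures.

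Our estimates are logarithmic, and our topology, convergence in measure, is weaker than $J_1$. We do not treat asymmetric $p$, scales below the threshold, or the threshold itself when $p$ is not a normal mixture.

Section 2 collects the tools. Section 3 states the main results and Section 4 gives their implications. The proofs are in Section 5, and Section 6 contains two applications. The published results that we use are stated in Appendix A.

## 2 Latent Scales and Discrete Compactness

The lemmas of this section are proved in Section 5.1. Throughout the paper, $\gamma=1+\alpha$, and we assume (1.2) together with at least one of the following conditions.

- **(U)** $V$ is locally absolutely continuous, and $V'(x)\ge c_0x/(1+x^2)$ for some $c_0>0$ and almost every $x>0$.
- **(N)** $p(x)=\int_0^\infty e^{-x^2/(2s^2)}m(ds)$ for a measure $m$ with $\int(1+s^{-2})\,m(ds)<\infty$.

Condition (U) holds, for example, if $V$ is $C^2$, $V''(0)>0$, $V'>0$ on $(0,\infty)$ and $xV'(x)\to\gamma$. The symmetric stable densities satisfy (N). The Student densities $p\propto(1+x^2)^{-\gamma/2}$ satisfy both conditions. They correspond to the Perona–Malik energy $\log(1+x^2)$ at any inverse temperature above $1/2$.

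Constants $C,c$ depend only on $d$ and $p$ unless subscripts indicate otherwise. A *cube* is a translate $B\subset\Lambda_n$ of some $\Lambda_L$, with edge set $E(B)$. We write $B^\circ$ for $B$ without its outer layer, and $E^\circ(B)=E(B^\circ)$. A function $w$ on $\Lambda_n$ is identified with the step function $w(\lfloor n\,\cdot\rfloor)$ on $Q$. For a vector field $G$ on $\bar Q$ and $e=(x,x+\mathbf e_i)$, put $G_e=G_i(x/n)$. Vectors $\xi\in\mathbb R^d$ are regarded as constant fields, and $\|\cdot\|$ is the norm of $L^2(Q)$.

**Lemma 2.1.** *We can write $p=\int_0^\infty K_s\,m(ds)$, where $m$ is a finite measure and $K_s(x)=e^{-x^2/(2s^2)}1\{|x|\le b(s)\}$ with $b(s)\in(0,\infty]$. There are $c_1,s_0>0$ such that $K_s(x)\ge1/2$ whenever $s\ge s_0$ and $|x|\le c_1s$. Under (N) we take $b\equiv\infty$.*

In particular $p$ is bounded and nonincreasing on $[0,\infty)$. By (1.2), $m$ has unbounded support. Also $m([x,\infty))\le2p(c_1x)$ for $x\ge s_0$. Hence, for every $\eta>0$ and $x>0$,
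$$
m([x,\infty))\le C_\eta x^{-\gamma+\eta},\qquad p(x)\ge c_\eta(1+x)^{-\gamma-\eta}, \tag{2.1}
$$
where in the first bound we take $x\ge1$.

Extend $\mathbf P$ to the law of $(\phi,s)$ proportional to $\prod_eK_{s_e}(\nabla_e\phi)\,m(ds_e)\,d\phi$. We call $s_e$ the *scale* of $e$, and we put
$$
\mathcal E_B(h)=\sum_{e\in E(B)}\frac{(\nabla_eh)^2}{s_e^2},\qquad\mathcal E=\mathcal E_{\Lambda_n}.
$$

**Lemma 2.2.** *Fix $s$. If $\ell$ is linear and $\ell(h)^2\le R\,\mathcal E(h)$ for all $h$, then $\mathbf E[e^{\ell(\phi)}\mid s]\le e^{R/2}$ and $\mathbf E[\ell(\phi)^2\mid s]\le R$.*

The next lemma is the source of the exponent $1+\alpha$. Only the edges of a spanning tree gain a factor from their size, and we may choose the tree.

**Lemma 2.3.** *Let $B$ be a connected subgraph of $\Lambda_n$, and let $T$ be any spanning tree of $B$. Given the scales off $B$, the law of the scales on $B$ is at most*
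$$
C_{|E(B)|}\prod_{e\in T}(1+s_e)\prod_{e\in E(B)}m(ds_e).
$$

Taking $B$ to be one edge shows that
$$
\mathbf P(s_e\in ds)\le C(1+s)\,m(ds). \tag{2.2}
$$
Under (N), the variables $s_e^{-2}$ are therefore uniformly integrable.

We often combine such bounds as follows. Suppose that $f_j\ge0$ is a function of the scales on $B_j$, and that the subgraphs $B_j$ are edge-disjoint. Successive conditioning shows that
$$
\mathbf E[f_j\mid\text{scales off }B_j]\le c_j\ \text{ for all }j\quad\Longrightarrow\quad\mathbf E\prod_jf_j\le\prod_jc_j. \tag{2.3}
$$

The scales may have infinite variance, but a weak edge can usually be bypassed. For $e\in E^\circ(\Lambda_n)$ parallel to $\mathbf e_i$, let $\Theta_e$ be the union of the two plaquettes that contain $e$ in the plane of $\mathbf e_i$ and $\mathbf e_{i+1}$, with indices taken modulo $d$. It consists of three edge-disjoint paths between the endpoints of $e$. Define
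$$
\hat s_e=\min_{\text{these paths }\pi}\ \max_{f\in\pi}s_f\ \le\ s_e.
$$
For $e\notin E^\circ(\Lambda_n)$, put $\hat s_e=\infty$.

**Lemma 2.4.** *For every cube $B$ and function $h$,*
$$
\sum_{e\in E^\circ(B)}\frac{(\nabla_eh)^2}{\hat s_e^2}\le C\,\mathcal E_B(h). \tag{2.4}
$$
*For every $e\in E^\circ(\Lambda_n)$ and $x\ge1$,*
$$
\mathbf P(\hat s_e>x\mid\text{scales off }\Theta_e)\le Cx^{-2-2\alpha}. \tag{2.5}
$$

We finish with two deterministic lemmas. Recall that $SBV$ is the space of $BV$ functions whose derivative has no Cantor part, and that $\nabla u$ is the density of the absolutely continuous part. For $u\in SBV(U)$ put
$$
\mathcal P(u;U)=\int_{J_u\cap U}|\nu_u|_1\,d\mathcal H^{d-1},\qquad\mathcal P(u)=\mathcal P(u;Q).
$$

**Lemma 2.5.** *Let $U\subset Q$ be an open cube, and consider only sites whose cells meet $U$. Let $w_n$ be uniformly bounded functions of these sites, and let $\Gamma_n$ be sets of $O(n^{d-1})$ edges. Put $g_e=n\nabla_ew_n$ for $e\notin\Gamma_n$ and $g_e=0$ for $e\in\Gamma_n$. Suppose that*
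$$
\lim_{\delta\to0}\limsup_{n\to\infty}\max_{|A|\le\delta n^d}n^{-d}\sum_{e\in A}|g_e|=0. \tag{2.6}
$$
*Then $(w_n)$ is relatively compact in $L^1(U)$. If $w_n\to w$, then $w\in SBV(U)$, the piecewise constant vector fields defined by $g$ converge weakly in $L^1(U)$ to $\nabla w$, and $\mathcal P(w;U)\le\liminf n^{1-d}|\Gamma_n|$.*

**Lemma 2.6.** *Let $u\in SBV(Q)$ be bounded, with $\|\nabla u\|+\mathcal P(u)<\infty$. Let $G$ be a polynomial vector field and $\eta\in(0,1)$. There are functions $U_n$ on $\Lambda_n$ and sets $\Gamma_n\subset E_n$ such that $|U_n|\le\|u\|_\infty$, $U_n\to u$ in $L^1(Q)$, $|\Gamma_n|\le(1+\eta)n^{d-1}\mathcal P(u)$, and*
$$
n^{-d}\sum_{e\notin\Gamma_n}(n\nabla_eU_n-G_e)^2\le\frac{16}\eta\|\nabla u-G\|^2+o(1).
$$
*If $\nabla u=0$, then $\nabla_eU_n=0$ for all $e\notin\Gamma_n$.*

## 3 Sample-Path Large Deviations

Let $\mathbb X$ be the Polish space of measurable functions $Q\to[-\infty,\infty]$ with the metric
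$$
D(u,v)=\int_Q|\arctan u-\arctan v|\,dy,
$$
which metrizes convergence in measure. Write $u^R=(-R)\vee u\wedge R$. If $u^R\in SBV(Q)$ for all $R$, put
$$
\mathcal D(u)=\sup_R\|\nabla u^R\|^2,\qquad\mathcal P(u)=\sup_R\mathcal P(u^R).
$$
Both suprema are increasing limits. For all other $u$, put $\mathcal D(u)=\mathcal P(u)=\infty$.

The speed, and the parameter that separates the two regimes, are
$$
v_n=n^{d-1}\log a_n,\qquad\lambda_n=\frac{a_n^2}{n\log a_n}.
$$
We prove the LDP in the following form. For every open $O\subset\mathbb X$ and closed $\mathsf C\subset\mathbb X$,
$$
\liminf_{n\to\infty}\frac1{v_n}\log\mathbf P(u_n\in O)\ge-\inf_OI, \tag{3.1}
$$
$$
\limsup_{n\to\infty}\frac1{v_n}\log\mathbf P(u_n+c\in\mathsf C\text{ for some }c\in\mathbb R)\le-\inf_{\mathsf C}I. \tag{3.2}
$$
The freedom in $c$ makes (3.2) slightly stronger than the usual upper bound.

### 3.1 Above the Threshold

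Define $I_\infty(u)=(1+\alpha)\mathcal P(u)$ if $\mathcal D(u)=0$, and $I_\infty(u)=\infty$ otherwise.

**Theorem 3.1.** *Let $d\ge2$ and $\alpha>0$. Assume (1.2) and either (U) or (N). If $a_n/\sqrt{n\log n}\to\infty$, or equivalently $\lambda_n\to\infty$, then $I_\infty$ has compact level sets, and (3.1) and (3.2) hold with $I=I_\infty$.*

*Proof sketch.* We construct a random cost $H$, the sum of an elastic part and a crack part. Up to a negligible event, its exponential moments of order less than one are $e^{o(v_n)}$ (Proposition 5.4). Surfaces of cost $O(v_n)$ are relatively compact, and the cost bounds the rate of every limit (Proposition 5.5). This gives (3.2). For (3.1) we translate a typical surface by a discretization of the target. The full proof is in Sections 5.3 and 5.4. ∎

### 3.2 At the Threshold

Let $S_n$ be the sum of $\nabla_e\phi$ over the edges of $E^\circ(\Lambda_n)$ that are parallel to $\mathbf e_1$, and let $\sigma_n^2=n^{-d}\operatorname{Var}S_n$.

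**Proposition 3.2.** *Under (1.2) and (N), $\sigma_n^2$ converges to a limit $\sigma^2\in(0,\infty)$.*

For $\lambda\in(0,\infty)$, define
$$
I_\lambda(u)=\frac\lambda{2\sigma^2}\,\mathcal D(u)+(1+\alpha)\,\mathcal P(u).
$$

**Theorem 3.3.** *Let $d\ge2$ and $\alpha>0$. Assume (1.2) and (N). If $\lambda_n\to\lambda\in(0,\infty)$, then $I_\lambda$ has compact level sets, and (3.1) and (3.2) hold with $I=I_\lambda$.*

For $a_n=c\sqrt{n\log n}$ we have $\lambda=2c^2$ and $v_n\sim\frac12n^{d-1}\log n$, which gives (1.4).

*Proof sketch.* The scheme is that of Theorem 3.1, but the elastic cost must now be evaluated exactly. By the FKG inequality, no environment makes a cube softer on average than it is with a free boundary (Lemma 5.1). This yields the upper bound. The definition of $\sigma^2$ forces this comparison to be almost an equality. From that we build correctors (Proposition 5.2), which yield the lower bound. ∎

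## 4 Implications

In this section and in Section 5, $\lambda=\lim\lambda_n\in(0,\infty]$, and the hypotheses of the corresponding theorem are in force.

### 4.1 Conditional Limit Theorem

**Corollary 4.1.** *Let $A\subset\mathbb X$ be closed with $\inf_AI_\lambda<\infty$, and let $A_*$ be the set of minimizers of $I_\lambda$ on $A$. Then $A_*$ is nonempty and compact. As $\eta\to0$, the upper and lower limits of $v_n^{-1}\log\mathbf P(D(u_n,A)<\eta)$ both tend to $-\inf_AI_\lambda$. For every $\delta>0$ and all sufficiently small $\eta$,*
$$
\mathbf P\big(D(u_n,A_*)\ge\delta\ \big|\ D(u_n,A)<\eta\big)\to0.
$$

*Proof.* Since the level sets are compact, the infimum of $I_\lambda$ over a decreasing family of closed sets tends to the infimum over their intersection. Apply this to $\{D(\cdot,A)\le\eta\}$, and to its intersection with $\{D(\cdot,A_*)\ge\delta\}$. In the second case the limit is strictly larger than $\inf_AI_\lambda$. Now use (3.1) and (3.2). ∎

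### 4.2 Infinite Heights Are Necessary

The function $R\,1\{y_1>1/2\}$ has rate $1+\alpha$ for every $R\ne0$. Once a piece of the surface is detached, moving it further is free at this speed. Hence the level sets are not compact among real-valued functions, even modulo constants. This is why $\mathbb X$ allows the values $\pm\infty$.

## 5 Proofs

Section 5.1 proves the lemmas of Section 2. Section 5.2 proves Proposition 3.2 and constructs the correctors. Sections 5.3 and 5.4 prove the upper and lower bounds of Theorems 3.1 and 3.3 together.

### 5.1 Proofs of Section 2

*Proof of Lemma 2.1.* Under (N) there is nothing to prove, so assume (U). For a small $c>0$, put $k(x,b)=\exp(-cx^2/(2(1+b^2)))$. We look for an integrable $g\ge0$ such that $p(x)=\int_x^\infty k(x,b)g(b)\,db$ for $x>0$. Both sides vanish at infinity, so it suffices to match derivatives. The resulting equation is $g+\mathcal Tg=f$, where
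$$
f(x)=\frac{-p'(x)}{k(x,x)},\qquad\mathcal Tg(x)=\frac{cx}{k(x,x)}\int_x^\infty\frac{k(x,b)}{1+b^2}\,g(b)\,db.
$$
Since $k\le1$ and $k(b,b)\ge e^{-c/2}$, condition (U) gives
$$
\mathcal Tf(x)\le\frac{ce^{c/2}\,x\,p(x)}{k(x,x)(1+x^2)}\le\frac{ce^{c/2}}{c_0}f(x).
$$
Choose $c$ so that $\mathcal Tf\le f/2$. Then $g=\sum_{j\ge0}\mathcal T^{2j}(f-\mathcal Tf)$ is a solution with $0\le g\le f$. Let $m$ be the image of $g(b)\,db$ under the map $s=\sqrt{(1+b^2)/c}$. Then $b(s)=\sqrt{cs^2-1}$, and the lower bound on $K_s$ follows. ∎

*Proof of Lemma 2.2.* Given $s$, the field is a centred Gaussian vector $X$ with density proportional to $e^{-\mathcal E/2}$, conditioned to lie in a symmetric convex set $\mathcal K$. The hypothesis says that $\operatorname{Var}\ell(X)\le R$. Completing the square gives
$$
\mathbf E[e^{\ell(X)};X\in\mathcal K]\le e^{R/2}\,\mathbf P(X+z\in\mathcal K)
$$
for some vector $z$. By (A1), the last probability is at most $\mathbf P(X\in\mathcal K)$. For the second claim, apply the first to $\tau\ell$ and let $\tau\to0$. ∎

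*Proof of Lemma 2.3.* Extend $T$ to a spanning tree $T'$ of $\Lambda_n$, and use the increments on $T'$ as coordinates. Let $\zeta$ denote the increments on $T$. They determine all increments on $B$. Integrate $\prod_{e\notin E(B)}K_{s_e}(\nabla_e\phi)$ over the remaining coordinates, and call the result $\Phi(\zeta)$. No edge of $T'\setminus T$ lies in $B$, so $\Phi$ is bounded. It is even, positive near $0$, and log-concave by (A1).

The conditional density of the scales on $B$ with respect to $\prod m(ds_e)$ is proportional to
$$
Z(s)=\int\Phi(\zeta)\prod_{e\in E(B)}K_{s_e}(\nabla_e\phi)\,d\zeta.
$$
Put $\delta=c_1s_0/|T|$ and $\Delta=[-\delta,\delta]^T$. By (A1), $\int_{z+\Delta}\Phi\le\int_\Delta\Phi$ for every $z$. Tile $\mathbb R^T$ by translates of $\Delta$, and bound the kernels off $T$ by $1$. This gives
$$
Z(s)\le\prod_{e\in T}\Big(\sum_{j\in\mathbb Z}\sup_{|x-2\delta j|\le\delta}e^{-x^2/(2s_e^2)}\Big)\int_\Delta\Phi\le C_{|T|}\prod_{e\in T}(1+s_e)\int_\Delta\Phi.
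$$
On $\Delta$, every increment on $B$ is at most $c_1s_0$ in absolute value. So $Z(s)\ge2^{-|E(B)|}\int_\Delta\Phi$ whenever all scales on $B$ are at least $s_0$. Since $m([s_0,\infty))>0$, normalizing proves the lemma. ∎

*Proof of Lemma 2.4.* Cauchy–Schwarz along the best path gives $(\nabla_eh)^2\le3\hat s_e^2\sum_{f\in\Theta_e}(\nabla_fh)^2/s_f^2$. Summing over $e$ gives (2.4).

If $\hat s_e>x$, then each of the three paths contains an edge of scale above $x$. There are nine choices of such a triple. Deleting two of its edges from $\Theta_e$ leaves a spanning tree. By Lemma 2.3 and (2.1), each choice has conditional probability at most $C_\eta x^{1-3\gamma+3\eta}$. Take $\eta=\alpha/3$. ∎

*Proof of Lemma 2.5.* We follow the chain-rule argument of Alberti and Mantegazza (1997). The $w_n$ are bounded in $BV(U)$, which gives compactness. Suppose $w_n\to w$, and consider any subsequence. By (2.6), along a further subsequence the fields $g$ converge weakly in $L^1$ to some $\bar g$. We may also assume that $n^{1-d}$ times the counting measure of the edges of $\Gamma_n$ in direction $i$ converges weakly to a measure $\tau_i$.

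Let $\psi:\mathbb R\to[0,1]$ be smooth. For $e\in\Gamma_n$ we have $|\nabla_e\psi(w_n)|\le1$. For $e=(x,x+\mathbf e_i)\notin\Gamma_n$ we have
$$
n\nabla_e\psi(w_n)=\psi'(w_n(x))\,g_e+O\big(|g_e|\min\{1,|g_e|/n\}\big).
$$
By (2.6), the error tends to zero in $L^1$. Passing to the limit gives
$$
|D_i\psi(w)-\psi'(w)\bar g_i\,dy|\le\tau_i
$$
as measures on $U$. By the chain rule (A4), the measure inside the absolute value has three mutually singular parts. Hence
$$
|\psi'(\tilde w)|\big(|\partial_iw-\bar g_i|\,dy+|D^c_iw|\big)\le\tau_i,\qquad|\psi(w^+)-\psi(w^-)|\,|\nu_i|\,\mathcal H^{d-1}|_{J_w}\le\tau_i.
$$
In the first inequality take $\psi(x)=(1+\sin kx)/2$ and $\psi(x)=(1+\cos kx)/2$, add the results, and let $k\to\infty$. This shows that $\bar g=\nabla w$ and $D^cw=0$. In the second, take the supremum over the countable family $\psi(x)=(1+\tanh k(x-r))/2$ with $k\in\mathbb N$ and $r\in\mathbb Q$. This gives $|\nu_i|\,\mathcal H^{d-1}|_{J_w}\le\tau_i$. Sum over $i$. ∎

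*Proof of Lemma 2.6.* Let $z$ be uniform on $[0,1)^d$, and put $U(x)=u((x+z)/n)$. Let $\Gamma$ be the set of edges whose image under $x\mapsto(x+z)/n$ meets $J_u$. By slicing (A4), $\mathbf E|\Gamma|\le n^{d-1}\mathcal P(u)$. Also, almost surely,
$$
n\nabla_eU=\int_0^1\partial_iu\big((x+z+\tau\mathbf e_i)/n\big)\,d\tau\qquad\text{for }e=(x,x+\mathbf e_i)\notin\Gamma.
$$
By Jensen's inequality, $n^{-d}\sum_{e\notin\Gamma}(n\nabla_eU-G_e)^2$ has mean at most $2\|\nabla u-G\|^2+o(1)$. By continuity of translations, $\mathbf E\|U-u\|_{L^1}\to0$.

Markov's inequality shows that the required bound on $|\Gamma|$ has probability at least $\eta/2$. Each of the other two quantities exceeds $8/\eta$ times its mean with probability at most $\eta/8$. So some $z$ satisfies all three requirements. ∎

### 5.2 The Effective Variance

Assume (N) throughout this subsection. For a cube $B$ and a function $f$ on $E^\circ(B)$, define
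$$
\mathcal Q_B(f)=\max_h\Big\{2\sum_{e\in E^\circ(B)}f_e\nabla_eh-\mathcal E_B(h)\Big\},\qquad\mathcal Q_n=\mathcal Q_{\Lambda_n}.
$$
This is a nonnegative quadratic form, and it is nondecreasing in the scales. The maximizer $\chi$ is unique up to a constant and is linear in $f$. It satisfies $\mathcal E_B(\chi)=\mathcal Q_B(f)$, and the associated bilinear form is $\mathcal Q_B(f,f')=\sum f'_e\nabla_e\chi$. For every $h$,
$$
\mathcal E_B(h-\chi)=\mathcal Q_B(f)-2\sum_{e\in E^\circ(B)}f_e\nabla_eh+\mathcal E_B(h). \tag{5.1}
$$
By (2.4) and Cauchy–Schwarz,
$$
\mathcal Q_B(f)\le C\sum_{e\in E^\circ(B)}f_e^2\hat s_e^2. \tag{5.2}
$$
The variables $\hat s_e^2$ in this sum are uniformly integrable by (2.5).

Given $s$, the field is centred Gaussian, and $\mathcal Q_n(f)$ is the variance of $\sum f_e\nabla_e\phi$. The law of the increments is invariant under the symmetries of $\Lambda_n$. Therefore
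$$
\mathbf E\mathcal Q_n(\xi)=\sigma_n^2n^d|\xi|^2\qquad(\xi\in\mathbb R^d).
$$

**Lemma 5.1.** *If $B$ is a cube of side $L$, then $\mathbf E[\mathcal Q_B(\xi)\mid\text{scales off }B]\le\sigma_L^2L^d|\xi|^2$.*

*Proof.* The argument is that of Buchholz (2021). Put $\kappa_e=s_e^{-2}$, and let $\tau_B(\kappa)$ be the spanning tree polynomial of $B$. Integrating out $\phi$ shows that the scales have density proportional to $\tau_{\Lambda_n}^{-1/2}$ with respect to $\prod m(ds_e)$.

The law with density proportional to $\tau_B^{-1/2}$ is the law of the scales in the model on $\Lambda_L$. Reweighting it by $(\tau_B/\tau_{\Lambda_n})^{1/2}$ gives the conditional law in the statement. By (A3), $-\frac12\log\tau_B$ has nonnegative mixed derivatives in $\kappa$. Also by (A3), the weight is nondecreasing in the conductances on $B$, because effective resistances are smaller in $\Lambda_n$ than in $B$. Since $\mathcal Q_B(\xi)$ is nonincreasing in $\kappa$, the claim follows from (A2) and truncation. ∎

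Fix $L\ge4$, and let $\mathfrak B$ be the family of cubes $Lk+\Lambda_L$ contained in $\Lambda_n$. Put
$$
E'=E^\circ(\Lambda_n)\setminus\bigcup_{B\in\mathfrak B}E^\circ(B),
$$
so that $|E'|\le C(1/L+L/n)n^d$. For a polynomial field $G$, let $G_B\in\mathbb R^d$ be its value at the lowest corner of $B/n$.

Write $G_e=f_e+f'_e$, where $f$ equals $G_B$ on each $E^\circ(B)$ and vanishes on $E'$. Since $\mathcal E\ge\sum_B\mathcal E_B$, we have $\mathcal Q_n(f)\le\sum_B\mathcal Q_B(G_B)$. The triangle inequality and (5.2) then give
$$
\mathcal Q_n(G)^{1/2}\le\Big(\sum_{B\in\mathfrak B}\mathcal Q_B(G_B)\Big)^{1/2}+\mathcal Q_n(f')^{1/2},\qquad\limsup_{n\to\infty}n^{-d}\mathbf E\mathcal Q_n(f')\le\frac{C_G}L. \tag{5.3}
$$

*Proof of Proposition 3.2.* Take $G=\mathbf e_1$ in (5.3). Lemma 5.1 and Minkowski's inequality give $\limsup_n\sigma_n\le\sigma_L+CL^{-1/2}$ for every $L$. Each $\sigma_L$ is finite by (5.2), so the limit exists and is finite. Testing the definition of $\mathcal Q_n(\mathbf e_1)$ with multiples of $h(x)=x_1$ gives $\sigma^2\ge1/\sup_{n,e}\mathbf Es_e^{-2}>0$. ∎

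For $0<\tau\le1/\rho$, Lemma 5.1 bounds the conditional mean of $\exp(\tau(\mathcal Q_B(G_B)\wedge\rho))$ by $\exp(\tau\sigma_L^2L^d|G_B|^2+\tau^2\rho^2)$. Apply (2.3) and take $\tau$ small. For any fixed $G,L,\rho$ and $\delta>0$, we find that
$$
\sum_{B\in\mathfrak B}\mathcal Q_B(G_B)\wedge\rho\le\big(\sigma_L^2\|G\|^2+\delta\big)n^d \tag{5.4}
$$
holds with probability at least $1-e^{-c'n^d}$ for large $n$, where $c'>0$.

For a random function $f$ on $E_n$, put $\|f\|_*^2=n^{-d}\,\mathbf E\sum_ef_e^2/s_e^2$.

**Proposition 5.2.** *For every polynomial field $G$ there are $s$-measurable functions $\psi_n$ on $\Lambda_n$, with $\max|\psi_n|=o(n)$ uniformly in $s$, such that*
$$
\limsup_{n\to\infty}\|G+\nabla\psi_n\|_*\le\|G\|/\sigma.
$$

*Proof.* Let $\chi^i$ be the maximizer for $\mathcal Q_n(\mathbf e_i/\sigma^2)$, normalized so that $\chi^i(x)-x_i$ has average zero on $\Lambda_n^\circ$.

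*Step 1: $\chi^i$ is close to $x_i$.* For fixed $L$, the variables $\mathcal Q_B(G_B)$ are uniformly integrable. Use (5.3) and (5.4), and let $n$, then $\rho$, then $L$ tend to infinity. We obtain
$$
\mathbf P\big(n^{-d}\mathcal Q_n(G)>\sigma^2\|G\|^2+\delta\big)\to0
$$
for every polynomial $G$ and every $\delta>0$.

For constant $\xi$, the variables $n^{-d}\mathcal Q_n(\xi)$ are uniformly integrable, and their means tend to $\sigma^2|\xi|^2$. By the last display, they converge to $\sigma^2|\xi|^2$ in probability. Now apply the display to $\xi+\tau G$, expand the quadratic form, and let $\tau\to0$ from both sides. This gives $n^{-d}\mathcal Q_n(\xi,G)\to\sigma^2\int\xi\cdot G$ in probability. In other words,
$$
n^{-d}\sum_{e\in E^\circ(\Lambda_n)}G_e\nabla_e(\chi^i-x_i)\to0\quad\text{in probability.}
$$

By (2.4), (2.5) and Cauchy–Schwarz, $n^{-d}\,\mathbf E\sum_{e\in E^\circ(\Lambda_n)}|\nabla_e\chi^i|$ is bounded. So the functions $(\chi^i-x_i)/n$ on $\Lambda_n^\circ$ are bounded in probability in $BV$, and hence tight in $L^1$. Every limit has zero derivative and zero average. Consequently there is a sequence $\delta_n\to0$ such that the proportion of sites with $|\chi^i(x)-x_i|>\delta_nn$ tends to zero in probability.

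*Step 2: the energy of $\chi^i$.* Put $\xi=\mathbf e_i/\sigma^2$. On each $E(B)$ with $B\in\mathfrak B$, let $\zeta^i$ be the gradient of the maximizer for $\mathcal Q_B(\xi)$. On all other edges let $\zeta^i=0$. Summing (5.1) over the cubes gives
$$
\sum_{e\in E_n}\frac{(\nabla_e\chi^i-\zeta^i_e)^2}{s_e^2}=\sum_B\mathcal Q_B(\xi)-\mathcal Q_n(\xi)+2\sum_{e\in E'}\xi_e\nabla_e\chi^i.
$$
The last term is at most $2\mathcal Q_n(\xi1_{E'})^{1/2}\mathcal Q_n(\xi)^{1/2}$. Taking expectations, we find
$$
\limsup_{n\to\infty}\|\nabla\chi^i-\zeta^i\|_*^2\le\frac{\sigma_L^2-\sigma^2}{\sigma^4}+\frac C{\sqrt L}, \tag{5.5}
$$
and the right side tends to zero as $L\to\infty$.

On $E(B)$, the function $\sum_i(G_B)_i\zeta^i$ has energy $\mathcal Q_B(G_B/\sigma^2)$. By Lemma 5.1 and (5.5),
$$
\limsup_{n\to\infty}\Big\|\sum_iG_i(x/n)\nabla_e\chi^i\Big\|_*\le\frac{\|G\|}\sigma, \tag{5.6}
$$
where $x$ is the first endpoint of $e$.

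Moreover, $(\zeta^i_e)^2/s_e^2\le\mathcal Q_B(\xi)$, and the right side is uniformly integrable for fixed $L$. So (5.5) and (2.2) imply that
$$
\|1_{A_n}\nabla\chi^i\|_*+\|1_{A_n}\|_*\to0 \tag{5.7}
$$
for any random edge sets $A_n$ with $\mathbf E|A_n|=o(n^d)$.

*Step 3: construction.* Let $w^i$ be $\chi^i-x_i$ truncated at $\pm\delta_nn$, and put $\psi_n(x)=\sum_iG_i(x/n)w^i(x)$. If no truncation occurs at the endpoints of $e$, then
$$
G_e+\nabla_e\psi_n=\sum_iG_i(x/n)\nabla_e\chi^i+O(\delta_n).
$$
On the other edges, $|G_e+\nabla_e\psi_n|\le C_G(1+\sum_i|\nabla_e\chi^i|)$. By Step 1, their expected number is $o(n^d)$. Now (5.6) and (5.7) finish the proof. ∎

### 5.3 The Upper Bound

The level sets of $I_\lambda$ are compact. To see this, apply Ambrosio's theorem (A4) to each truncation $u^R$, and extract a diagonal subsequence.

Write $a=a_n$. Since $\lambda>0$, we have $a^2/n\to\infty$. Fix $0<\varepsilon<\min\{\frac14,\frac\alpha{2+2\alpha}\}$, and put
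$$
t=a^{1-\varepsilon},\qquad F=\{e\in E_n:\hat s_e>t\},\qquad W(\rho)=\sum_{e:\ \rho<\hat s_e\le t}\hat s_e^2.
$$
The set $F$ includes the $O(n^{d-1})$ edges outside $E^\circ(\Lambda_n)$.

**Lemma 5.3.**

*(a) For every $x>0$ there is $K$ such that $\mathbf P(|F|>Kn^{d-1})\le e^{-xv_n}$ for large $n$.*

*(b) There are $s$-measurable events $\Omega_n$ with $v_n^{-1}\log\mathbf P(\Omega_n^c)\to-\infty$ and the following two properties. First, for every $\delta>0$ there is $\rho$ such that*
$$
W(\rho)\le\delta\lambda_nn^d\quad\text{on }\Omega_n\text{ for large }n. \tag{5.8}
$$
*Second, if $\lambda<\infty$, then for all $L,\rho,\delta$ and every $G$ with rational coefficients, (5.4) holds on $\Omega_n$ for large $n$.*

*Proof.* Colour $E^\circ(\Lambda_n)$ with a bounded number of colours, so that the graphs $\Theta_e$ of any one colour are edge-disjoint. It suffices to estimate the contribution of one colour, which we denote by $F'$ and $W'$.

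By (2.5) and the choice of $\varepsilon$, the conditional probability of $\hat s_e>t$ is at most $a^{-\alpha}/n$ for large $n$. So (2.3) gives $\mathbf Ea^{\alpha|F'|}\le\exp(dn^{d-1})$. Part (a) follows from Markov's inequality.

Next, $e^x\le1+2x$ on $[0,1]$. So (2.5) and (2.3) give, for $\rho\ge1$,
$$
\mathbf E\exp(W'(\rho)/t^2)\le\exp(C\rho^{-2\alpha}n^d/t^2).
$$
Given $\delta'>0$, take $\rho$ so large that $C\rho^{-2\alpha}\le\delta'\lambda_n$ for large $n$. Then
$$
\mathbf P\big(W'(\rho)>2\delta'\lambda_nn^d\big)\le\exp\big(-\delta'n^{d-1}a^{2\varepsilon}/\log a\big),
$$
which is superexponentially small at speed $v_n$. If $\lambda<\infty$, then $v_n=o(n^d)$, so the failure of (5.4) is superexponentially unlikely as well.

Countably many values of the parameters suffice. List the corresponding events, and let $\Omega_n$ be the intersection of the first $k(n)$ of them, where $k(n)\to\infty$ slowly enough. ∎

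Since $W(0)\le W(\rho)+d\rho^2n^d$, property (5.8) implies that $W(0)=O(\lambda_nn^d)$ uniformly on $\Omega_n$.

We now define the cost $H=H^{\rm el}+H^{\rm cr}$. The elastic part is
$$
H^{\rm el}=\frac12\min_h\Big\{\mathcal E(h)+\mu\sum_x(\phi(x)-h(x))^2\Big\},\qquad\mu=\frac{(\log a)^{3/2}}{na^2}.
$$

For the crack part, put $k_0=\lceil3/\varepsilon\rceil$ and $M=(k_0+2)^2$, and fix an integer $L\ge M$. For a cube $B$ of side $L$, let $Y_B$ be the largest number of edges of scale above $t$ that can be deleted from $B$ without disconnecting it. For $z\in\Lambda_L$, let $\mathfrak B^z$ be the family of cubes $z+Lk+\Lambda_L$ contained in $\Lambda_n^\circ$. Put
$$
N=\max_{z\in\Lambda_L}\sum_{B\in\mathfrak B^z}Y_B1\{Y_B\ge k_0\},\qquad H^{\rm cr}=(\gamma-2\varepsilon)N\log t.
$$

**Proposition 5.4.** *For every $K$ and every $\theta\in(0,1)$,*
$$
\mathbf E\big[e^{\theta H};\ \Omega_n,\ |F|\le Kn^{d-1}\big]\le e^{o(v_n)}.
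$$

*Proof.* Suppose that deleting a set $\Gamma$ of $k$ edges leaves $B$ connected. Then some spanning tree of $B$ avoids $\Gamma$. Apply Lemma 2.3 with this tree, use (2.1), and sum over $\Gamma$. This gives
$$
\mathbf P(Y_B\ge k\mid\text{scales off }B)\le C_{L,\varepsilon}\,t^{-(\gamma-\varepsilon)k}.
$$
Since $t^{\varepsilon k_0}\ge n$, the conditional mean of $t^{(\gamma-2\varepsilon)Y_B1\{Y_B\ge k_0\}}$ is at most $1+C_{L,\varepsilon}/n$. By (2.3),
$$
\mathbf Ee^{H^{\rm cr}}\le L^d\exp(C_{L,\varepsilon}n^{d-1})=e^{o(v_n)}.
$$
As $H^{\rm cr}$ is a function of $s$, it remains to show that $\mathbf E[e^{\theta H^{\rm el}}\mid s]\le e^{o(v_n)}$ uniformly on the given event.

Let $\Delta_s$ be the weighted Laplacian whose quadratic form is $\mathcal E$. Let $\omega_k$ be its nonzero eigenvalues, with orthonormal eigenvectors $f_k$. Then
$$
H^{\rm el}=\frac12\sum_k\frac{\mu\omega_k}{\mu+\omega_k}\langle f_k,\phi\rangle^2.
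$$
Linearize each square by writing $e^{x^2/2}=\mathbf Ee^{xZ}$ with independent standard normal variables $Z$, and apply Lemma 2.2. We obtain
$$
\mathbf E[e^{\theta H^{\rm el}}\mid s]\le\prod_k\Big(1-\frac{\theta\mu}{\mu+\omega_k}\Big)^{-1/2}\le\exp\Big(\frac{\operatorname{tr}\mu(\mu+\Delta_s)^{-1}}{2(1-\theta)}\Big).
$$

Let $\Delta'$ be the Laplacian with conductances $\hat s_e^{-2}$ on the edges $e\notin F$ parallel to $\mathbf e_1$, and with no other edges. By (2.4), $\Delta_s\ge c\Delta'$. The graph of $\Delta'$ consists of at most $n^{d-1}+|F|$ paths, each with at most $n$ vertices.

On one such path, the trace of the pseudo-inverse is $\mathbf E\sum_x(X(x)-\bar X)^2$. Here $X$ is a Gaussian walk with step variances $\hat s_e^2$, and $\bar X$ is its average. This trace is at most $n\sum\hat s_e^2$, with the sum taken over the path. Therefore
$$
\operatorname{tr}\mu(\mu+\Delta_s)^{-1}\le n^{d-1}+|F|+C\mu nW(0)=O\big(n^{d-1}\sqrt{\log a}\big)=o(v_n).\qquad∎
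$$

**Proposition 5.5.** *Along a subsequence, consider configurations $(\phi,s)$ in $\Omega_n$ with $|F|\le Kn^{d-1}$ and $H\le yv_n$. Let $c_n$ be any real numbers. Along a further subsequence, $u_n+c_n$ converges in $\mathbb X$ to a function $u$ with*
$$
(1-4\varepsilon)\,I_\lambda(u)\le y+CM^dK/L.
$$

*Proof.* Let $h$ be the minimizer in the definition of $H^{\rm el}$, and put $w_n=h/a+c_n$. Then
$$
\|u_n+c_n-w_n\|^2\le\frac{2yv_n}{\mu a^2n^d}=\frac{2y}{\sqrt{\log a}}\to0.
$$
So it suffices to study $w_n$. Truncation reduces increments, so for every $R$,
$$
\frac{\lambda_n}2\,n^{-d}\,\mathcal E(nw_n^R)\le\frac{H^{\rm el}}{v_n}\le y. \tag{5.9}
$$

*Step 1: compactness.* Put $g_e=n\nabla_ew_n^R$ for $e\notin F$, and $g_e=0$ for $e\in F$. By (2.4), (5.9) and Cauchy–Schwarz, every edge set $A$ satisfies
$$
n^{-d}\sum_{e\in A}|g_e|\le C\sqrt y\,\Big(\frac{\rho^2|A|+W(\rho)}{\lambda_nn^d}\Big)^{1/2}. \tag{5.10}
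$$
Together with (5.8), this gives (2.6). Apply Lemma 2.5 on $Q$ with $\Gamma_n=F$, for each integer $R$, and extract a diagonal subsequence. Along it, $w_n\to u$ in $\mathbb X$ for some $u$. Moreover $u^R\in SBV(Q)$, and $g$ converges weakly to $\nabla u^R$.

If $\lambda=\infty$, then (5.10) with $A=E_n$ shows that $\nabla u^R=0$.

*Step 2: the elastic term.* Let $\lambda<\infty$. Fix a polynomial field $G$ with rational coefficients. Consider the family $\mathfrak B$ of Section 5.2, with a side $L'$ unrelated to $L$. Call $B\in\mathfrak B$ *regular* if $\sum_{e\in E^\circ(B)}\hat s_e^2\le\rho$.

For large $n$, a regular cube has no edge of $F$ in $E^\circ(B)$, and (5.2) gives $\mathcal Q_B(G_B)\le C_G\rho$. By the definition of $\mathcal Q_B$ and by (5.4),
$$
n^{-d}\mathcal E(nw_n^R)\ge2n^{-d}\sum_{B\text{ regular}}\ \sum_{e\in E^\circ(B)}(G_B)_e\,g_e-\sigma_{L'}^2\|G\|^2-o(1).
$$
At most $|F|+W(0)/\rho$ cubes are not regular. So the proportion of edges missing from the double sum vanishes as $n$, then $\rho$, then $L'$ tend to infinity. By (2.6) and weak convergence,
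$$
\liminf_{n\to\infty}n^{-d}\mathcal E(nw_n^R)\ge2\int_QG\cdot\nabla u^R-\sigma^2\|G\|^2.
$$
Take the supremum over $G$ and use (5.9). This gives
$$
\frac\lambda{2\sigma^2}\|\nabla u^R\|^2\le\liminf_{n\to\infty}\frac{H^{\rm el}}{v_n}. \tag{5.11}
$$

*Step 3: the crack term.* The set $F$ may contain scattered edges that $N$ does not count. We remove their effect by modifying $w=w_n^R$ at $o(n^d)$ sites.

For $B\in\mathfrak B^z$, consider the connected components of $B$ after the edges of $F$ are deleted. Call a component *large* if it has at least $M$ sites, and call the sites of the other components *stray*. Every stray site is within distance $M$ of $F$, so there are $O(n^{d-1})$ of them.

Call an edge *exceptional* if it joins two different cubes of $\mathfrak B^z$, and either lies in $F$ or has a stray endpoint. At most $CM^d|F|$ edges are within distance $M$ of $F$. Each of them joins two different cubes for at most a fraction $1/L$ of the shifts $z$. We may therefore choose $z$ so that at most $CM^dKn^{d-1}/L$ edges are exceptional.

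Now fix $B\in\mathfrak B^z$. If it has no large component, put $w'=0$ on $B$ and $\Gamma_B=\emptyset$.

Otherwise, let $\mathcal C_1,\dots,\mathcal C_r$ be its large components. Attach the other components to them one at a time, each through an edge of $B$. This partitions $B$ into connected sets $P_j\supset\mathcal C_j$. Put $w'=w$ on $\mathcal C_j$. On $P_j\setminus\mathcal C_j$, let $w'$ be the value of $w$ at one fixed site of $\mathcal C_j$. Let $\Gamma_B$ be the set of edges of $B$ that join different sets $P_j$. These edges lie in $F$, so their scales exceed $t$.

If $r=1$, then $\Gamma_B$ is empty. If $r\ge2$, then each $P_j$ and its complement in $B$ both have at least $M$ sites. By (A5), $P_j$ has at least $M^{1-1/d}\ge\sqrt M$ boundary edges in $B$. Hence $|\Gamma_B|\ge r\sqrt M/2$. If we keep $r-1$ suitable edges of $\Gamma_B$ and delete the rest, then $B$ stays connected. So
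$$
Y_B\ge|\Gamma_B|-r\ge\max\big\{(1-\varepsilon)|\Gamma_B|,\ k_0\big\}.
$$
Summing over the cubes gives $(1-\varepsilon)\sum_B|\Gamma_B|\le N$.

Let $\Gamma'$ consist of the sets $\Gamma_B$ and the exceptional edges. An edge $e\notin\Gamma'$ between two cubes satisfies $n\nabla_ew'=g_e$. An edge $e\notin\Gamma'$ inside a cube $B$ satisfies $n|\nabla_ew'|\le\sum_{f\in E(B)}|g_f|$. So the pair $(w',\Gamma')$ satisfies (2.6). Since $w'=w$ at all sites that are not stray, $w'\to u^R$ in $L^1$.

Apply Lemma 2.5 on an open cube $U$ with $\bar U\subset Q$, and then let $U\uparrow Q$. We obtain
$$
\mathcal P(u^R)\le\frac1{1-\varepsilon}\liminf_{n\to\infty}\frac N{n^{d-1}}+\frac{CM^dK}L.
$$
Since $H^{\rm cr}/v_n=(\gamma-2\varepsilon)(1-\varepsilon)Nn^{1-d}$, it follows that
$$
(1-4\varepsilon)\,\gamma\,\mathcal P(u^R)\le\liminf_{n\to\infty}\frac{H^{\rm cr}}{v_n}+\frac{CM^dK}L.
$$
Add (5.11) if $\lambda<\infty$, and let $R\to\infty$. ∎

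*Proof of (3.2).* Let $0<x<\inf_{\mathsf C}I_\lambda$, and let $\varepsilon$ be small. Choose $K$ from Lemma 5.3(a). Then choose $L$ so large that the error $CM^dK/L$ in Proposition 5.5 is at most $\varepsilon$. Put $y=(1-4\varepsilon)x-\varepsilon$.

For large $n$, no configuration in $\Omega_n$ with $|F|\le Kn^{d-1}$ and $H\le yv_n$ has $u_n+c\in\mathsf C$ for any $c$. Otherwise Proposition 5.5 would produce a point of $\mathsf C$ with rate at most $x$. By Proposition 5.4 with $\theta=1-\varepsilon$, the probability in (3.2) is therefore at most
$$
\mathbf P(\Omega_n^c)+e^{-xv_n}+e^{-(1-\varepsilon)yv_n+o(v_n)}.
$$
Take logarithms, divide by $v_n$, and let $n\to\infty$. Then let $\varepsilon\to0$ and $x\uparrow\inf_{\mathsf C}I_\lambda$. ∎

### 5.4 The Lower Bound

Let $u\in O$ with $I_\lambda(u)<\infty$. Since $u^R\to u$ and $I_\lambda(u^R)\le I_\lambda(u)$, we may assume that $|u|\le R$. Fix $\eta\in(0,1)$ so small that $O$ contains the ball of radius $4\eta$ around $u$.

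*Step 1: the shift.* If $\lambda=\infty$, take $G=0$ and $\psi_n=0$. If $\lambda<\infty$, take a polynomial field $G$ with $\|G-\nabla u\|^2\le\eta^3$, and take $\psi_n$ from Proposition 5.2. Let $U_n$ and $\Gamma_n$ be given by Lemma 2.6, and let $\Gamma$ be $\Gamma_n$ together with the edges at the origin. Define
$$
h(0)=0,\qquad h(x)=a\big(U_n(x)+\psi_n(x)/n\big)\quad(x\ne0).
$$
Then $|h|\le(R+1)a$ for large $n$, and $h/a\to u$ in $L^1$, both uniformly in $s$.

Put $\mathcal E'=\sum_{e\notin\Gamma}(\nabla_eh)^2/s_e^2$. If $\lambda=\infty$, then $\nabla_eh=0$ off $\Gamma$, so $\mathcal E'=0$. If $\lambda<\infty$, then for $e\notin\Gamma$,
$$
\frac na\nabla_eh=(n\nabla_eU_n-G_e)+(G_e+\nabla_e\psi_n).
$$
Since $a^2n^{d-2}=\lambda_nv_n$, Lemma 2.6, (2.2) and Proposition 5.2 give
$$
\limsup_{n\to\infty}\frac{\mathbf E\mathcal E'}{v_n}\le\lambda\Big(\frac{\|\nabla u\|}\sigma+C\eta\Big)^2. \tag{5.12}
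$$

*Step 2: typical surfaces.* Consider the symmetric set
$$
\mathcal S=\Big\{\phi:\ \int_Q\min(1,|u_n|)\,dy\le\eta,\quad\sum_{e\in\Gamma}\log\Big(1+\frac{|\nabla_e\phi|}a\Big)\le|\Gamma|\Big\}.
$$
We claim that $\mathbf P(\mathcal S)\to1$. By Lemma 2.2, Jensen's inequality and (2.2),
$$
\mathbf E\log(1+|\nabla_e\phi|/a)\le C\int\log(1+s/a)\,(1+s)\,m(ds)\to0,
$$
uniformly in $e$. This handles the second condition. It also shows that $\phi(\mathbf 1)/a\to0$ in probability, where $\mathbf 1=(1,\dots,1)$.

Each $x\in\Lambda_n^\circ$ is joined to $\mathbf 1$ by a path of at most $dn$ edges in $\Lambda_n^\circ$. Lemmas 2.2 and 2.4 then give $\mathbf E(\phi(x)-\phi(\mathbf 1))^2\le Cn=o(a^2)$. This handles the first condition.

*Step 3: change of variables.* For large $n$, if $\phi\in\mathcal S$ then $(\phi+h)/a\in O$. Let $s'=(s_e)_{e\notin\Gamma}$. Given $s'$, the density of $\phi$ is proportional to
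$$
\prod_{e\notin\Gamma}K_{s_e}(\nabla_e\phi)\prod_{e\in\Gamma}p(\nabla_e\phi).
$$
Fix a value of $s$, and treat $h=h(s)$ as a deterministic function. Replacing $\phi$ by $\phi+h$ multiplies this density by
$$
\exp\Big(-\frac{\mathcal E'}2-\sum_{e\notin\Gamma}\frac{\nabla_eh\,\nabla_e\phi}{s_e^2}\Big)\prod_{e\in\Gamma}\frac{p(\nabla_e\phi+\nabla_eh)}{p(\nabla_e\phi)}.
$$
Indeed, either $\lambda<\infty$ and the kernels are Gaussian, or $\nabla_eh=0$ off $\Gamma$.

On $\mathcal S$, the product over $\Gamma$ is at least $(c_{\eta,R}\,a^{-\gamma-\eta})^{|\Gamma|}$, by (2.1) and the bound $p\le p(0)$. The sum in the exponent is odd in $\phi$, while $\mathcal S$ and the conditional density are symmetric. Since $\cosh\ge1$, we conclude that for almost every $s$,
$$
\mathbf P(u_n\in O\mid s')\ge\big(c_{\eta,R}\,a^{-\gamma-\eta}\big)^{|\Gamma|}e^{-\mathcal E'/2}\,\mathbf P(\mathcal S\mid s').
$$

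By Markov's inequality, $\mathcal E'\le(1+\eta)\mathbf E\mathcal E'$ with probability at least $\eta/2$. By Step 2, $\mathbf P(\mathcal S\mid s')\ge1/2$ with probability tending to one. Taking expectations gives
$$
\liminf_{n\to\infty}\frac{\log\mathbf P(u_n\in O)}{v_n}\ge-(1+\eta)\Big((\gamma+\eta)\mathcal P(u)+\frac12\limsup_{n\to\infty}\frac{\mathbf E\mathcal E'}{v_n}\Big).
$$
Use (5.12) if $\lambda<\infty$, and let $\eta\to0$. This proves (3.1), and completes the proofs of Theorems 3.1 and 3.3. ∎

## 6 Applications

We solve the variational problem explicitly for one event in each regime.

### 6.1 The Spread of the Heights

Fix $q\in(0,1/2)$. Let $R_n$ be the difference between the $\lceil qn^d\rceil$-th largest and the $\lceil qn^d\rceil$-th smallest value of $\phi$. Under the hypotheses of Theorem 3.1, we claim that
$$
\lim_{n\to\infty}\frac{\log\mathbf P(R_n\ge a_n)}{n^{d-1}\log a_n}=-(1+\alpha)\,\iota(q),\qquad\iota(q)=\min_{1\le k\le d}k\,q^{1-1/k}.
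$$

The event says that $u_n+c\in A$ for some $c$, where $A$ is the closed set
$$
A=\big\{u:\ |\{u\le0\}|\ge q,\ |\{u\ge1\}|\ge q\big\}.
$$
Let $u\in A$ have finite rate, and apply Lemma 2.6 to its truncation at level $2$. The set $\{U_n>1/2\}$ has its edge boundary inside $\Gamma_n$. This set and its complement each have at least $(q-o(1))n^d$ sites. So (A5) gives $\mathcal P(u)\ge\iota(q)$, and (3.2) gives the upper bound.

For the lower bound, take $q<q'<1/2$ and $E=(0,q'^{1/k})^k\times(0,1)^{d-k}$. The function $2\cdot1_E-1/2$ lies in the interior of $A$, and its jump set has area $kq'^{1-1/k}$. Apply (3.1) and let $q'\downarrow q$.

The optimal piece to detach is a cube in a corner when $q$ is small, and a slab when $q$ is near $1/2$.

### 6.2 Griffith's Criterion

Assume the hypotheses of Theorem 3.3, and fix $b>0$ and $\ell\in(0,1)$. We pull two ends of the sample apart, across a gap of width $\ell$:
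$$
A=\Big\{u:\ u\le0\text{ a.e. on }\{y_1<\tfrac{1-\ell}2\},\quad u\ge b\text{ a.e. on }\{y_1>\tfrac{1+\ell}2\}\Big\}.
$$
Let $u\in A$ have finite rate, and let $R>b$. On almost every line parallel to $\mathbf e_1$, the function $u^R$ either jumps or has Dirichlet integral at least $b^2/\ell$. By slicing,
$$
\inf_AI_\lambda=\min\Big\{\frac{\lambda b^2}{2\sigma^2\ell},\ 1+\alpha\Big\}.
$$
The first value is attained by the linear ramp across the gap, and the second by a function with one flat crack. A minimizer has no derivative in the other directions, so it depends on $y_1$ alone.

Put $b_c=\sigma\sqrt{2(1+\alpha)\ell/\lambda}$. By Corollary 4.1, the conditioned surface stretches linearly across the gap if $b<b_c$. If $b>b_c$, it breaks along a single hyperplane and is flat on both sides. In the original units, the critical displacement is
$$
a_nb_c\sim\sigma\sqrt{(1+\alpha)\,\ell\,n\log n}.
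$$
This is the counterpart for surfaces of the classical threshold $\sigma\sqrt{(\alpha-2)\,n\log n}$ between the normal and big-jump regimes of a random walk, which exists only for $\alpha>2$.

## Appendix A: Inequalities and Other Cited Results

**(A1)** (Prékopa, 1973; Anderson, 1955.) Marginals of log-concave functions are log-concave. Consequently, if $f$ is even and log-concave and $\mathcal K$ is symmetric and convex, then $\int_{z+\mathcal K}f\le\int_{\mathcal K}f$ for all $z$.

**(A2)** (FKG inequality; Karlin and Rinott, 1980.) Suppose that a probability measure on $(0,\infty)^k$ has a positive smooth density $f$ with respect to a product measure, and that $\partial_i\partial_j\log f\ge0$ for $i\ne j$. Then any two bounded nondecreasing functions have nonnegative covariance.

**(A3)** (Kirchhoff and Rayleigh; see Lyons and Peres, 2016.) For a finite connected graph with conductances $\kappa$, let $\tau(\kappa)=\sum_T\prod_{e\in T}\kappa_e$, summed over spanning trees. Then $\tau$ is the determinant of the Laplacian with one row and the corresponding column removed. The derivative $\partial_{\kappa_e}\log\tau$ is the effective resistance between the endpoints of $e$. Effective resistances do not increase when conductances increase or edges are added.

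**(A4)** (Ambrosio et al., 2000, Sections 3.10–3.11 and Theorems 4.7, 4.8 and 5.22.)

- *Chain rule.* If $w\in BV$ is bounded and $\psi\in C^1$, then
$$
D\psi(w)=\psi'(w)\nabla w\,dy+\psi'(\tilde w)D^cw+(\psi(w^+)-\psi(w^-))\,\nu_w\,\mathcal H^{d-1}|_{J_w},
$$
where $\tilde w$ is the approximate limit of $w$.
- *Slicing.* If $w\in SBV$, its restriction to almost every line parallel to $\mathbf e_i$ is in $SBV$. The restriction has derivative $\partial_iw$, and it jumps exactly where the line meets $J_w$. The integral of the number of jumps over all such lines is $\int_{J_w}|\nu_i|\,d\mathcal H^{d-1}$.
- *Ambrosio's theorem.* A sequence in $SBV(Q)$ with $\|w\|_\infty+\|\nabla w\|+\mathcal P(w)$ bounded has a subsequence that converges in $L^1$ to an element of $SBV(Q)$. Both $\|\nabla w\|$ and $\mathcal P(w)$ are lower semicontinuous along it.

**(A5)** (Bollobás and Leader, 1991.) If $S\subset\Lambda_L$ and $|S|\le L^d/2$, then the number of edges of $\Lambda_L$ that leave $S$ is at least
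$$
\min_{1\le k\le d}k\,|S|^{1-1/k}L^{d/k-1}\ \ge\ |S|^{1-1/d}.
$$
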